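\documentclass{amsart}
\usepackage{amssymb}

\title{Dense families and ultrafilters on successors of regular cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\Ch}{Ch}
\newcommand{\pCh}{\pi\!\Ch}
\newcommand{\res}{\mathbin{\restriction}}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{claim}[definition]{Claim}
\newtheorem{theorem}{Theorem}
{\theoremstyle{definition}
\newtheorem{remark}[definition]{Remark}
\newtheorem*{notation}{Notation}}

\begin{document}

\begin{abstract}
We show without large cardinals that if $\kappa$ is the successor of a regular cardinal, then $2^\kappa$ can be arbitrarily large while some family of $\kappa^+$ unbounded subsets of $\kappa$ has a member inside every unbounded subset of $\kappa$. For $\kappa=\omega_1$ this answers a question of Kunen. In the resulting model the reaping number of $\kappa$ is $\kappa^+$, and every uniform ultrafilter on $\kappa$ has $\pi$-character $\kappa^+$ and character $2^\kappa$.
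\end{abstract}

\maketitle

\section{Introduction}

A typical cardinal invariant of the continuum is the least size of a family of infinite subsets of $\omega$ which is rich in some prescribed sense. Two classical examples measure how many sets are needed to decide every subset of $\omega$:
\begin{itemize}
\item $\mathfrak r$, for families whose members cannot all be split by one set.
\item $\mathfrak u$, for families which generate a non-principal ultrafilter.
\end{itemize}
Both can be $\aleph_1$ while the continuum is large. One might also ask for a family with a member inside every infinite set. On $\omega$ this gives nothing new, because there is an almost disjoint family of size $2^{\aleph_0}$.

All three notions make sense at an uncountable cardinal $\kappa$. The first question about each is whether it can be separated from $2^\kappa$, and ideally whether it can be $\kappa^+$ while $2^\kappa$ is large. The third is now interesting as well, since Baumgartner \cite{Baumgartner} showed that there need not be an almost disjoint family of size $2^\kappa$.

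\begin{definition}
Let $\kappa$ be regular, and let $\mathcal F\subseteq[\kappa]^\kappa$.
\begin{itemize}
\item $\mathcal F$ is {\em dense} if every $A\in[\kappa]^\kappa$ contains a member of $\mathcal F$. The {\em density} $D(\kappa)$ is the least size of a dense family.
\item A set $S$ {\em splits} $R$ if $|R\cap S|=|R\setminus S|=\kappa$. The {\em reaping number} $\mathfrak r(\kappa)$ is the least size of a family $\mathcal F$ such that no set splits all its members.
\item $\mathcal F$ is a {\em $\pi$-base} for a uniform ultrafilter $U$ on $\kappa$ if every set in $U$ contains a tail of some member of $\mathcal F$. It is a {\em base} if also $\mathcal F\subseteq U$. The least sizes of a $\pi$-base and of a base are the {\em $\pi$-character} $\pCh(U)$ and the {\em character} $\Ch(U)$.
\item $\mathfrak u(\kappa)$ is the least character of a uniform ultrafilter on $\kappa$.
\end{itemize}
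\end{definition}

For every uniform ultrafilter $U$ on $\kappa$ we have
\[
\kappa^+\le\mathfrak r(\kappa)\le\pCh(U)\le\min\{\Ch(U),D(\kappa)\}\le2^\kappa .
\]
Here are some of the known ways to make these cardinals, or their analogues at singular cardinals, less than $2^\kappa$:
\begin{itemize}
\item (Garti and Shelah \cite{GS}; Garti, Gitik and Shelah \cite{GGS}) From large cardinals, $\mathfrak u(\kappa)<2^\kappa$ is consistent for singular strong limit $\kappa$, including $\aleph_\omega$.
\item (Garti, Magidor and Shelah \cite{GMS}; Cummings and Morgan \cite{CM}) At such a cardinal many characters can occur at once. The first paper treats countable cofinality. The second treats uncountable cofinality, and realises every regular cardinal strictly between $\kappa$ and $2^\kappa$.
\item (D\v zamonja and Shelah \cite{DS}; Brooke-Taylor, Fischer, Friedman and Montoya \cite{BFFM}) One can force $\mathfrak u(\kappa)<2^\kappa$ for $\kappa$ supercompact.
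\item (Ben-Neria and Garti \cite{BG}) From $o(\kappa)=\kappa^{+3}$ one can force $\mathfrak r(\kappa)=\kappa^+<2^\kappa$ with $\kappa$ inaccessible.
\item (Raghavan and Shelah \cite{RS}) From large cardinals, $\mathfrak u(\kappa)<2^\kappa$ is consistent for $\kappa=2^{\aleph_0}$ and for $\kappa=\aleph_{\omega+1}$. The method does not apply to the $\aleph_n$.
\item (Folklore) Add $\aleph_\omega$ Cohen reals to a model of GCH. For $0<n<\omega$, every unbounded subset of $\omega_n$ has an unbounded subset added by fewer than $\aleph_\omega$ of the reals. So $D(\omega_n)\le\aleph_\omega<2^{\aleph_n}$.
\end{itemize}
See also Fischer and Soukup \cite{FS} on $\mathfrak r(\kappa)$, and Kojman \cite{Kojman} on density.

None of these constructions gives the value $\kappa^+$ at a successor cardinal $\kappa$. Kunen asked whether $D(\omega_1)=\aleph_2<2^{\aleph_1}$ is consistent; this is Problem 8.4 in Miller's list \cite{Miller}. We give a positive answer at every successor $\kappa=\nu^+$ of a regular cardinal, and so at every uncountable $\aleph_n$. Starting from GCH, we force that
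\[
\mathfrak r(\kappa)=D(\kappa)=\kappa^+\quad\text{and}\quad\mathfrak u(\kappa)=2^\kappa=\lambda,
\]
where $\lambda$ is any cardinal of cofinality greater than $\kappa$. The value $\kappa^+$ of the first two cardinals can also be replaced by any $\theta\in(\kappa,\lambda]$ with $\cf(\theta)\ne\kappa$ (see Theorems \ref{main} and \ref{main2} in Section \ref{mainsection}).

Two obstacles shape the construction:
\begin{itemize}
\item We must add more than $\kappa^+$ subsets of $\nu$ (Lemma \ref{arithmetic}), so $\kappa$-closed forcing is of no use.
\item No $\kappa$-cc forcing over a model of GCH can succeed (Lemma \ref{obstacle}). So we need conditions of size $\kappa$ which add subsets of $\nu$ without collapsing $\kappa$.
\end{itemize}
Our main tool is a version of Cohen forcing whose conditions are small modifications of the members of a generic coherent family. The family is spread over $\lambda$ coordinates, but it has to be added without increasing $2^\kappa$. This is the main technical difficulty.

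The paper is organised as follows:
\begin{itemize}
\item Section \ref{basic} contains two ZFC facts about dense families and ultrafilters.
\item Section \ref{background} rules out $\kappa$-cc forcing and describes the plan of the proof.
\item In Section \ref{scaffolds} we add a Kurepa tree with some extra structure.
\item In Section \ref{colourings} we force a coherent colouring of this tree.
\item In Section \ref{analysis} we use the colouring to define the main forcing, and analyse its names.
\item Section \ref{mainsection} contains the main theorems.
\end{itemize}

\begin{notation}
We use the following conventions:
\begin{itemize}
\item In a forcing poset, $q\le p$ means that $q$ is stronger than $p$.
\item From Section \ref{background} on, $\nu$ is an infinite regular cardinal, $\kappa=\nu^+$ and $\cf(\lambda)>\kappa$. A set is {\em small} if its size is less than $\nu$, and $f\subseteq_\nu g$ means that $f\setminus g$ is small. Partial functions are identified with their graphs.
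\item $T_\gamma$ is level $\gamma$ of a tree $T$. If $t$ is a node on level at least $\beta$, or a cofinal branch, then $t\res\beta$ is the node it determines on level $\beta$. We write $A\res\beta$ for $\{t\res\beta:t\in A\}$.
\end{itemize}
\end{notation}

\section{Dense families and ultrafilters}\label{basic}

The arguments in this section are standard, and we include them for completeness.

\begin{lemma}\label{arithmetic}
If $\kappa$ is regular and $2^{<\kappa}\le\kappa^+$, then $D(\kappa)=2^\kappa$.
\end{lemma}

\begin{proof}
Write ${}^{<\kappa}2$ as an increasing union of $\kappa^+$ sets $Q_\zeta$ of size $\kappa$. For $x\in{}^\kappa2$, the set of proper initial segments of $x$ is contained in some $Q_\zeta$. These sets are almost disjoint, and a dense family is at least as large as any almost disjoint family. So $2^\kappa\le\kappa^+\cdot D(\kappa)=D(\kappa)$.
\end{proof}

The first half of the next proof is the familiar fact that a uniform ultrafilter on $\nu^+$ is $\nu$-decomposable; see \cite{KP}.

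\begin{lemma}\label{character}
If $\nu$ is regular and $U$ is a uniform ultrafilter on $\nu^+$, then $\Ch(U)\ge\mathfrak r(\nu)$.
\end{lemma}

\begin{proof}
We first find $h:\nu^+\to\nu$ which is unbounded on every set in $U$. Fix injections $e_\beta:\beta\to\nu$ for $\beta<\nu^+$. If one of the functions $\beta\mapsto e_\beta(\alpha)$, each defined on a tail of $\nu^+$, is unbounded on every set in $U$, we are done. Otherwise there are $\epsilon<\nu$ and distinct $\alpha_i$ for $i<\nu$ such that each set $A_i=\{\beta>\alpha_i:e_\beta(\alpha_i)<\epsilon\}$ is in $U$. Every $\beta$ lies in fewer than $\nu$ of these sets, and $h(\beta)=\sup\{i:\beta\in A_i\}$ is as required.

Let $\mathcal B$ be a base for $U$, so that $|\mathcal B|>\nu^+$. The sets $h[B\setminus\alpha]$ for $B\in\mathcal B$ and $\alpha<\nu^+$ are unbounded in $\nu$. Every subset of $\nu$ contains or is disjoint from one of them.
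\end{proof}

\section{Background for the construction}\label{background}

This section explains the shape of the proof. Nothing in it is used later.

\subsection{Why chain conditions do not suffice}

The following observation may well be folklore.

\begin{lemma}\label{obstacle}
Assume GCH. If a $\kappa$-cc complete Boolean algebra $\mathbb B$ forces $2^\kappa>\kappa^+$, then it forces $\mathfrak r(\kappa)>\kappa^+$.
\end{lemma}

\begin{proof}
Let $\dot R_\zeta$ for $\zeta<\kappa^+$ be names for unbounded subsets of $\kappa$. Any $\kappa^+$ elements of $\mathbb B$ generate a complete subalgebra $\mathbb A$ of size at most $\kappa^+$. Since $\mathbb A$ forces $2^\kappa=\kappa^+$, the quotient by $\mathbb A$ is forced to be atomless. So there is $a\in\mathbb B$ such that every non-zero element of $\mathbb A$ meets both $a$ and its complement.

Build an increasing chain $\langle\mathbb A_\alpha:\alpha<\kappa\rangle$ of such subalgebras, with such an element $a_\alpha\in\mathbb A_{\alpha+1}$ for each $\mathbb A_\alpha$, and with all values $\|\alpha\in\dot R_\zeta\|$ in $\mathbb A_0$. By the $\kappa$-cc the union of the chain is a complete subalgebra. Define $\dot S$ by $\|\alpha\in\dot S\|=a_\alpha$.

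For $\alpha_0<\kappa$, the value $b=\|\dot R_\zeta\setminus\alpha_0\subseteq\dot S\|$ lies in some $\mathbb A_{\alpha_1}$ with $\alpha_1\ge\alpha_0$. If $b\ne0$, choose $\alpha\ge\alpha_1$ with $b\wedge\|\alpha\in\dot R_\zeta\|\ne0$. This element lies in $\mathbb A_\alpha$ and is below $a_\alpha$, a contradiction. The complement of $\dot S$ is treated in the same way, so $\dot S$ is forced to split every $\dot R_\zeta$.
\end{proof}

\subsection{Cohen forcing with large conditions}

Consider the usual forcing with small conditions for adding $\lambda$ subsets of $\nu$. A name for an unbounded subset of $\kappa$ yields a $\Delta$-system of $\kappa$ conditions, each putting some ordinal into the set. We would like the union of $\kappa$ many of them to be a condition.

We therefore admit conditions of size $\kappa$, but only those which are contained, up to a small error, in members of a fixed family of partial functions. The family is $\kappa^+$-directed under $\subseteq_\nu$. So any $\kappa$ conditions can be absorbed, up to small errors, into a single one, and below that condition they behave like Cohen conditions. The resulting poset is akin to Grigorieff forcing \cite{Grigorieff} and to forcing with a coherent Suslin tree.

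To add the family without increasing $2^\kappa$, we take the coordinates to be branches of a Kurepa tree of height $\kappa^+$, and pull the partial functions back from its levels. The tree carries a structure modelled on Velleman's morasses with linear limits \cite{Velleman} and Koszmider's semimorasses \cite{KoszmiderSemi}. The way we enforce coherence modulo small sets is modelled on Koszmider's ccc forcing for a strong chain in $\mathcal P(\omega_1)$ \cite{KoszmiderChain}. A rank function on the tree takes the place of Todorcevic's $\rho$-function \cite{Todorcevic}.

\section{Scaffolds}\label{scaffolds}

\subsection{The tree}

Suppose that $T$ is a tree, and that each limit ordinal $\gamma$ below its height is assigned a {\em ladder}
\[
\langle(\gamma[i],X^\gamma_i):i<\tau_\gamma\rangle,\qquad\gamma[i]<\gamma,\quad X^\gamma_i\subseteq T_\gamma .
\]
For $\beta\le\gamma$, a set $A\subseteq T_\gamma$ is {\em $\beta$-thin} if $t\mapsto t\res\beta$ is injective on $A$, and for every limit $\zeta\in(\beta,\gamma]$ there is $i<\tau_\zeta$ with $A\res\zeta\subseteq X^\zeta_i$. The following are immediate:
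\begin{itemize}
\item If $A\subseteq T_\gamma$ is $\beta$-thin, $A'\subseteq A$ and $\beta\le\beta'\le\gamma'\le\gamma$, then $A'\res\gamma'$ is $\beta'$-thin.
\item If $A$ is $\gamma$-thin and $A\res\gamma$ is $\beta$-thin, then $A$ is $\beta$-thin.
\end{itemize}

\begin{definition}
A tree $T$ with ladders is a {\em scaffold} if:
\begin{enumerate}
\item $T_0=\nu$, all levels have size at most $\kappa$, and each node has at most two immediate successors.
\item Each $\tau_\gamma$ is a limit ordinal with $\tau_\gamma\le\kappa$. The sequence $\langle\gamma[i]:i<\tau_\gamma\rangle$ is strictly increasing, continuous and cofinal in $\gamma$.
\item The sequence $\langle X^\gamma_i:i<\tau_\gamma\rangle$ is $\subseteq$-increasing and continuous with union $T_\gamma$, and $X^\gamma_i$ is $\gamma[i]$-thin.
\item For limit $j<\tau_\gamma$, the ladder at $\gamma[j]$ is $\langle(\gamma[i],X^\gamma_i\res\gamma[j]):i<j\rangle$.
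\end{enumerate}
\end{definition}

Given a scaffold of height $\kappa^+$ and a set $\Lambda$ of cofinal branches, a {\em chart} is a pair $(u,\beta)$ such that $u\subseteq\Lambda$, the map $b\mapsto b\res\beta$ is injective on $u$, and $u\res\gamma$ is $\beta$-thin for all $\gamma\in[\beta,\kappa^+)$. A chart remains a chart if we shrink $u$ or increase $\beta$.

\begin{lemma}\label{scaffoldexists}
Assume GCH. There is a cofinality-preserving forcing which adds no $\kappa$-sequences of ordinals, and adds a scaffold of height $\kappa^+$ with distinct cofinal branches
\[
\Lambda=\{b_{\xi,n}:\xi<\lambda,\ n<\nu\}
\]
such that $b_{\xi,n}\res0=n$, and for every $u\in[\Lambda]^{\le\kappa}$ there is $\beta$ making $(u,\beta)$ a chart.
\end{lemma}

\begin{proof}
A condition is a triple $(S,u,h)$ where:
\begin{itemize}
\item $S$ is a scaffold of height $\gamma+1<\kappa^+$, whose level $\zeta$ is a subset of $\{\zeta\}\times\kappa$ for $\zeta>0$.
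\item $u\subseteq\lambda\times\nu$ meets every set $\lambda\times\{n\}$.
\item $h$ is a bijection from $u$ to the top level of $S$, with $h(\xi,n)\res0=n$.
\end{itemize}
A condition $(S',u',h')$ extends it if $S'$ end-extends $S$, $u'\supseteq u$, $h'(z)\res\gamma=h(z)$ for $z\in u$, and $h'[u]$ is $\gamma$-thin.

Suppose that $(S,u,h)$ and $(S,u',h')$ are conditions and $h,h'$ agree on $u\cap u'$. Add a new level with one node for each $z\in u\cup u'$, placed above $h(z)$ or $h'(z)$. This gives a common extension. Taking the two conditions equal, we can raise the height. Obtaining the second from the first by renaming one element of $u$, we can add any given pair to $u$. There are only $2^\kappa=\kappa^+$ possible scaffolds $S$, so the $\Delta$-system lemma also gives the $\kappa^{++}$-cc.

The forcing is $(\kappa+1)$-strategically closed. At successor rounds player II raises the height. At a limit round $j\le\kappa$, let II's earlier moves be $(S_i,u_i,h_i)$, with top levels $\beta_i$, for $i<j$. Put $\gamma=\sup_i\beta_i$ and $u=\bigcup_iu_i$. Player II adds to $\bigcup_iS_i$ a level $\gamma$ with one node $h(z)$ for each $z\in u$, lying above all the nodes $h_i(z)$. Its ladder is $\langle(\beta_i,h[u_i]):i<j\rangle$. The definition of the ordering makes $h[u_i]$ a $\beta_i$-thin set. Continuity and clause (4) hold because the earlier limit moves followed the same rule. So this is a condition below all previous moves.

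Hence no $\kappa$-sequences are added, cofinalities are preserved, and the generic scaffold has height $\kappa^+$. The maps $h$ in the generic filter determine the branches $b_{\xi,n}$. Any set of at most $\kappa$ pairs is contained in the second component $u$ of a condition in the generic filter. If that condition has top level $\beta$, the corresponding branches form a chart with $\beta$.
\end{proof}

From now on $V$ denotes this extension, and $T$ and $\Lambda$ are fixed. In $V$ we have $\nu^{<\nu}=\nu$, $2^\nu=\kappa$ and $2^\kappa=\kappa^+$, and every power $\mu^\kappa$ has its GCH value. For $t$ on a limit level $\gamma$, write $t[i]=t\res\gamma[i]$, and let $k(t)$ be the least $k$ with $t\in X^\gamma_k$.

\subsection{A forest inside the tree}

A {\em forest} is a transitive relation contained in $<_T$, under which the predecessors of each node are linearly ordered. Fix injections $e_\gamma:T_\gamma\to\kappa$. We define a forest $\prec$ and a {\em rank} $\varrho:T\to\kappa$ by recursion on levels:
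\begin{itemize}
\item Nodes on level $0$ have no predecessors.
\item If $t\in T_{\gamma+1}$, then $s\prec t$ if and only if $s\preceq t\res\gamma$.
\item If $t\in T_\gamma$ with $\gamma$ limit, let $J(t)$ be the set of $i\in[k(t),\tau_\gamma)$ such that $i\le\varrho(t[k(t)])$ and $\langle t[l]:k(t)\le l\le i\rangle$ is $\prec$-increasing. Then $s\prec t$ if and only if $s\preceq t[i]$ for some $i\in J(t)$.
\item If $t\in T_\gamma$ has $\prec$-predecessors, $\varrho(t)$ is their common rank. Otherwise $\varrho(t)=e_\gamma(t)$.
\end{itemize}
By induction $\prec$ is a forest along which $\varrho$ is constant, and each node has at most $\nu$ predecessors. The set $J(t)$ is a possibly empty initial segment of $[k(t),\tau_\gamma)$.

\begin{lemma}\label{rank}
\leavevmode
\begin{enumerate}
\item For $\xi<\kappa$, each level has at most $\nu$ nodes of rank at most $\xi$.
\item Let $j<\tau_\gamma$ be a limit ordinal and $t\in X^\gamma_j$. For $i<j$ we have $t[j]\in X^{\gamma[j]}_i$ if and only if $t\in X^\gamma_i$. Moreover $J(t[j])=J(t)\cap j$.
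\item If $t$ has $\prec$-predecessors but no greatest one, then $t$ is on a limit level $\gamma$, $J(t)=[k(t),\tau_\gamma)$ and $\tau_\gamma\le\varrho(t)$.
\item If $A\subseteq T_\gamma$ is $\beta$-thin, then $t\res\beta\preceq t$ for all but at most $\nu$ nodes $t\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use induction on levels. Level $0$ and successor levels are clear. On a limit level, consider a node $t$ of rank at most $\xi$ which has predecessors. It satisfies $k(t)\le\xi$, and it is determined by $k(t)$ together with $t[k(t)]$, a node of the same rank. The nodes without predecessors have distinct ranks.

(2) The first assertion follows from clause (4) in the definition of a scaffold, since $t\mapsto t[j]$ is injective on $X^\gamma_j$. Thus $k(t[j])=k(t)$, and the definitions of $J(t[j])$ and $J(t)$ agree below $j$.

(3) The node is on a limit level, and $J(t)=[k(t),j)$ for a limit ordinal $j\le\varrho(t)$. If $j<\tau_\gamma$, then (2) gives $t[l]\prec t[j]$ for all $l\in J(t)$. So $j\in J(t)$, a contradiction.

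(4) We use induction on $\gamma$, the cases $\gamma=\beta$ and $\gamma$ successor being immediate. For limit $\gamma>\beta$, choose $i$ with $A\subseteq X^\gamma_i$ and $\beta\le\gamma[i]$. By induction and (1), each of the following holds with at most $\nu$ exceptions:
\begin{itemize}
\item $t\res\beta\preceq t[i]$ for $t\in A$.
\item $t[l]\prec t[l']$ for $t\in X^\gamma_l$, where $l<l'\le i$ are fixed.
\item $\varrho(t[l])\ge i$ for $t\in X^\gamma_l$, where $l\le i$ is fixed.
\end{itemize}
There are at most $\nu$ such statements. If $t\in A$ is not an exception to any of them, then $i\in J(t)$ and $t\res\beta\preceq t[i]\prec t$.
\end{proof}

\section{Coherent colourings}\label{colourings}

Order the three symbols $0,1,*$ by putting $*$ below the incomparable elements $0$ and $1$. We write $\sqsubseteq$ for this ordering, and read $*$ as ``undefined''. A {\em colouring} is a partial function from $T$ to $\{0,1,*\}$. A colouring $d$ is {\em monotone} for a forest $\lhd$ if $d(s)\sqsubseteq d(t)$ whenever $s\lhd t$ are in its domain.

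Such a $d$ has a {\em canonical extension} to a total $\lhd$-monotone colouring. Give $t$ the largest value taken by $d$ on the chain $\{s:s\unlhd t\}$, or $*$ if there is none.

We want to force a total $\prec$-monotone colouring for which the failures of monotonicity along any thin set form a small set. By Lemma \ref{rank}(4) there are automatically at most $\nu$ failures.

\subsection{Frames}

A {\em promise of level $\gamma$} is a pair $(A,\beta)$ where $\beta<\gamma$ and $A\subseteq T_\gamma$ is $\beta$-thin. The level is regarded as part of the data. For a set $\Phi$ of promises, let $\Gamma(\Phi)$ be the set of all $\beta$ and $\gamma$ occurring in this way. For limit $\gamma$ put
\[
I_\gamma=I_\gamma(\Phi)=\{i<\tau_\gamma:(X^\gamma_i,\gamma[i])\in\Phi\}.
\]

\begin{definition}
A set $\Phi$ of promises is a {\em frame} if:
\begin{itemize}
\item[(F1)] Whenever $(A,\beta)\in\Phi$ has level $\gamma+1$, either $\beta=\gamma$ or $(A\res\gamma,\beta)\in\Phi$.
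\item[(F2)] Whenever $(A,\beta)\in\Phi$ has limit level $\gamma$, there is $i\in I_\gamma$ such that $A\subseteq X^\gamma_i$ and either $\beta=\gamma[i]$, or $\beta<\gamma[i]$ and $(A\res\gamma[i],\beta)\in\Phi$.
\item[(F3)] If $i+1\in I_\gamma$ then $i\in I_\gamma$. If $l<i$ are in $I_\gamma$ then $(X^\gamma_l\res\gamma[i],\gamma[l])\in\Phi$.
\end{itemize}
A set $E\subseteq T$ is {\em $\Phi$-closed} if:
\begin{itemize}
\item[(E1)] Whenever $t\in E$ and $\beta\in\Gamma(\Phi)$ is below the level of $t$, we have $t\res\beta\in E$.
\item[(E2)] Whenever $(A,\beta)\in\Phi$, $t\in A$ and $t\res\beta\in E$, we have $t\in E$.
\end{itemize}
\end{definition}

We will often use the following consequence of (E1) and (E2). If $(A,\beta)\in\Phi$ has level $\gamma$, then
\begin{equation}\label{outside}
t\in A\setminus E\quad\Longrightarrow\quad t\res\zeta\notin E\ \text{ for all }\zeta\in[\beta,\gamma].
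\end{equation}

\begin{lemma}\label{closure}
\leavevmode
\begin{enumerate}
\item Every small set of promises is contained in a small frame. Given $\delta<\kappa$, we may arrange that $\delta\in I_\gamma$ whenever $\tau_\gamma=\kappa$ and $I_\gamma\neq\emptyset$.
\item If $\Phi$ is a small frame, every small set of nodes is contained in a small $\Phi$-closed set.
\end{enumerate}
Any strict upper bound for the levels involved at the outset remains one.
\end{lemma}

\begin{proof}
If $\nu>\omega$, close off in $\omega$ steps. So let $\nu=\omega$.

(1) We use induction on the highest level $\gamma$ of a promise. If $\gamma$ is a successor, add the promises required by (F1) for that level. If $\gamma$ is a limit, choose a finite set $I\subseteq\tau_\gamma$ which is closed under immediate predecessors and contains:
\begin{itemize}
\item the present $I_\gamma$;
\item for each promise $(A,\beta)$ of level $\gamma$, an index $i$ with $A\subseteq X^\gamma_i$ and $\beta\le\gamma[i]$;
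\item the ordinal $\delta$, if $\tau_\gamma=\kappa$.
\end{itemize}
Add the promises $(X^\gamma_i,\gamma[i])$ for $i\in I$, and the finitely many promises of lower level now required by (F2) and (F3). In either case, apply the induction hypothesis to the promises of level less than $\gamma$.

(2) First close under (E1). Then go through the finitely many $\beta\in\Gamma(\Phi)$ in increasing order. At step $\beta$, add the nodes required by (E2) for promises $(A,\beta)$, and their restrictions to levels in $\Gamma(\Phi)$. Only finitely many nodes are added, because $t\mapsto t\res\beta$ is injective on $A$. All new nodes are on levels above $\beta$, so the earlier steps are not disturbed.
\end{proof}

Let $\Phi$ be a frame and let $E$ be $\Phi$-closed. A {\em promised edge} is a pair $(t\res\beta,t)$ with $(A,\beta)\in\Phi$ and $t\in A\setminus E$. Let $\lhd$ be the transitive closure of $\prec$ together with the promised edges. For $t$ on a limit level $\gamma$, put
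\[
K(t)=\begin{cases}J(t)&\text{if }t\in E,\\ J(t)\cup\{i\in I_\gamma:t\in X^\gamma_i\}&\text{if }t\notin E.\end{cases}
\]

\begin{lemma}\label{forest}
The relation $\lhd$ is a forest. Moreover:
\begin{enumerate}
\item If $t\in T_{\gamma+1}$, then $s\lhd t$ if and only if $s\unlhd t\res\gamma$.
\item If $t$ is on a limit level, then $s\lhd t$ if and only if $s\unlhd t[i]$ for some $i\in K(t)$.
\item If $t\in E$, then $s\lhd t$ if and only if $s\prec t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(t\res\beta,t)$ be a promised edge. If $t\in T_{\gamma+1}$, then (F1) and \eqref{outside} give $t\res\beta\unlhd t\res\gamma$. If $t$ is on a limit level, then (F2) and \eqref{outside} give $i\in K(t)$ with $t\res\beta\unlhd t[i]$. Together with the definition of $\prec$, this proves (1) and (2).

For (3), let $t\in E$. Every node $s\preceq t$ on a level in $\Gamma(\Phi)$ belongs to $E$. So no promised edge ends at any $s\preceq t$.

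To see that $\lhd$ is a forest we use induction on levels. By (1) and (2), it is enough to show that $t[l]\lhd t[i]$ whenever $t$ is on a limit level $\gamma$ and $l<i$ are in $K(t)$. If $i\in J(t)$, then $l\in J(t)$ and $t[l]\prec t[i]$. Otherwise $t\notin E$ and $i\in I_\gamma$. If $l\in I_\gamma$, then $(t[l],t[i])$ is a promised edge by (F3) and \eqref{outside}.

In the remaining case $l\in J(t)\setminus I_\gamma$. Let $j$ be the largest non-successor ordinal with $j\le i$. By (F3) we have $[j,i]\subseteq I_\gamma$, so $l<j$ and $t\in X^\gamma_j$. Lemma \ref{rank}(2) gives $t[l]\prec t[j]$, and $t[j]\unlhd t[i]$ by the previous case.
\end{proof}

\subsection{The forcing $\mathbb S$}

\begin{definition}
A condition in $\mathbb S$ is a pair $p=(\Phi_p,\sigma_p)$, where $\Phi_p$ is a small frame and $\sigma_p$ is a $\prec$-monotone colouring whose domain $E_p$ is small and $\Phi_p$-closed. We put $q\le p$ if $\Phi_q\supseteq\Phi_p$, $\sigma_q\supseteq\sigma_p$, and
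\[
\sigma_q(t\res\beta)\sqsubseteq\sigma_q(t)\quad\text{whenever }(A,\beta)\in\Phi_p\text{ and }t\in(A\cap E_q)\setminus E_p .
\]
\end{definition}

The poset $\mathbb S$ has size $\kappa^+$. It is $\nu$-closed, since we may take unions along small decreasing sequences. We say that $p$ {\em mentions} the levels in $\Gamma(\Phi_p)$ and the levels which meet $E_p$.

Let $\lhd_p$ be the forest determined by $\Phi_p$ and $E_p$. A total colouring {\em obeys} $p$ if it is $\lhd_p$-monotone and extends $\sigma_p$. By Lemma \ref{forest}(3), $\sigma_p$ is $\lhd_p$-monotone, so its canonical extension obeys $p$. If $q\le p$, every colouring which obeys $q$ also obeys $p$: a promised edge of $p$ either is a promised edge of $q$, or has both ends in $E_q$.

\begin{lemma}\label{amalgam}
Suppose that a total colouring $c$, in $V$ or in an $\mathbb S$-generic extension, obeys each member of a small set $P\subseteq\mathbb S$. Let $\Phi_0$ be a small set of promises and $E_0$ a small set of nodes. Then $P$ has a lower bound $q$ with $\Phi_0\subseteq\Phi_q$, $E_0\subseteq E_q$ and $\sigma_q\subseteq c$.
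\end{lemma}

\begin{proof}
Take any small frame $\Phi$ containing $\Phi_0$ and all $\Phi_p$ for $p\in P$. Take any small $\Phi$-closed set $E$ containing $E_0$ and all $E_p$. The restriction of $c$ to $E$ is in $V$ by $\nu$-closure, and $q=(\Phi,c\res E)$ is as required.
\end{proof}

It follows that if $G$ is generic, then $c_G=\bigcup_{p\in G}\sigma_p$ is a total colouring which obeys every $p\in G$. Every promise $(A,\beta)$ in $V$ belongs to $\Phi_p$ for some $p\in G$. Therefore
\begin{equation}\label{coherence}
\{t\in A:c_G(t\res\beta)\not\sqsubseteq c_G(t)\}\text{ is small.}
\end{equation}

\begin{lemma}\label{Scc}
$\mathbb S$ is $\kappa$-cc.
\end{lemma}

\begin{proof}
Suppose that $W$ is an antichain of size $\kappa$, and let $\eta<\kappa^+$ exceed every level mentioned by a member of $W$. Let $M$ be an elementary submodel of some large $H(\chi)$ which has size $\nu$, includes $\nu$, is closed under small sequences, and contains $W$, $\eta$ and the objects of Section \ref{scaffolds}. Put $\delta=M\cap\kappa$. We note two facts:
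\begin{itemize}
\item[(M1)] $T\cap M$ is closed under $\prec$-predecessors. If $(A,\beta)\in M$ is a promise, then $t\res\beta\prec t$ for all $t\in A\setminus M$, by Lemma \ref{rank}(4).
\item[(M2)] Let $\gamma\in M\cap\kappa^+$ be a limit ordinal. Either $\tau_\gamma<\delta$ and $M\cap\gamma$ is cofinal in $\gamma$, or $\tau_\gamma=\kappa$ and $M\cap\gamma$ is a cofinal subset of $\gamma[\delta]$.
\end{itemize}

Choose $p_0\in W\setminus M$. By Lemma \ref{closure} and the proof of Lemma \ref{amalgam}, there is $p\le p_0$ which mentions only levels below $\eta$, and has $\delta\in I_\gamma$ whenever $\tau_\gamma=\kappa$ and $I_\gamma\ne\emptyset$. Below, $E$, $I_\gamma$, $K$ and $\lhd$ refer to $p$. Fix a colouring $c_p$ which obeys $p$.

\begin{claim}
If $t\in E\setminus M$ has a $\prec$-predecessor in $M$, then it has a greatest such predecessor $\hat t$.
\end{claim}

\begin{proof}
Let $t'\preceq t$ be least with $t'\notin M$. The predecessors of $t$ in $M$ are exactly the predecessors of $t'$. Suppose that there is no greatest one. By Lemma \ref{rank}(3), $t'$ is on a limit level $\gamma$, we have $t'[i]\in M$ for all $i\in[k(t'),\tau_\gamma)$, and $\tau_\gamma\le\varrho(t')$. Since $t'$ has the same rank as a node in $M$, it follows that $\tau_\gamma<\delta$.

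If $\gamma\in M$ then $t'\in M$, because $t'$ is the only member of $X^\gamma_k$ above $t'[k]$ for $k=k(t')$. So $\gamma\notin M$. Let $\gamma^*=\min(M\setminus\gamma)$, which exists because $\gamma<\eta$. Then $\gamma^*$ is a limit ordinal and $\sup(M\cap\gamma^*)=\gamma$, so $\gamma=\gamma^*[\delta]$ by (M2). This gives $\tau_\gamma=\delta$, a contradiction.
\end{proof}

Let $\bar\sigma$ be the restriction of $c_p$ to the set consisting of $E\cap M$ and all the nodes $\hat t$. Let $Z$ be the set of pairs $(\gamma,i)$ such that $\gamma\in M$ is a limit ordinal, $i<\delta$, and
\[
i\in I_\gamma\qquad\text{or}\qquad\bigl(\delta\in I_\gamma\text{ and }i\in I_{\gamma[\delta]}\bigr).
\]
The sets $\bar\sigma$, $Z$ and $E\cap M$ are small subsets of $M$, so they belong to $M$. Call a total colouring $c$ {\em suitable} if it extends $\bar\sigma$, and $c(t[i])\sqsubseteq c(t)$ whenever $(\gamma,i)\in Z$ and $t\in X^\gamma_i\setminus(E\cap M)$.

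For such $\gamma$, $i$ and $t$ we have $t[i]\lhd t$. If $t\notin M$, this follows from (M1). If $t\in M$ then $t\notin E$. Either $(t[i],t)$ is a promised edge, or by \eqref{outside} both $(t[i],t[\delta])$ and $(t[\delta],t)$ are promised edges.

Extend $p$ to a condition whose colouring includes $\bar\sigma$. Every colouring which obeys this extension is suitable. By elementarity there are $p_1\in W\cap M$ and $q\le p_1$ in $M$ such that every colouring which obeys $q$ is suitable. Choose $c_q\in M$ which obeys $q$, and let $d$ be the union of $\sigma_p$ with the restriction of $c_q$ to $T\cap M$. This is a function because $c_q$ extends $\bar\sigma$.

\begin{claim}
$d$ is $\lhd$-monotone.
\end{claim}

\begin{proof}
Let $s\lhd t$ be in $\dom(d)$. We use induction on the level of $t$.

Suppose first that $t\in E\setminus M$, so that $s\prec t$ by Lemma \ref{forest}(3). If $s\in E$, we use the monotonicity of $\sigma_p$. If $s\in M$, then $s\preceq\hat t$ and
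\[
d(s)=c_q(s)\sqsubseteq c_q(\hat t)=c_p(\hat t)\sqsubseteq c_p(t)=d(t).
\]

Now suppose that $t\in M$. By induction it suffices to find $t'\in M$ with $s\unlhd t'<_Tt$ and $c_q(t')\sqsubseteq c_q(t)$. On a successor level, take the immediate predecessor of $t$. On a limit level $\gamma$, choose $i\in K(t)$ with $s\unlhd t[i]$. If $i<\delta$, then either $i\in J(t)$, or $(\gamma,i)\in Z$ and $t\in X^\gamma_i\setminus E$. In both cases $t'=t[i]$ works.

Finally let $i\ge\delta$. Since $J(t)\subseteq\delta$, we have $t\notin E$ and $i\in I_\gamma$. Thus $\tau_\gamma=\kappa$ and $\delta\in I_\gamma$. Since $k(t)<\delta$, also $t\in X^\gamma_\delta$ and $t[\delta]\lhd t$. For $\zeta\in[\gamma[\delta],\gamma)$, the node $t\res\zeta$ is outside $M$ by (M2) and outside $E$ by \eqref{outside}. So $s$ is on a level below $\gamma[\delta]$, and $s\lhd t[\delta]$ because $\lhd$ is a forest.

Choose $l\in K(t[\delta])$ with $s\unlhd t[l]$. Then $l<\delta$. By Lemma \ref{rank}(2), either $l\in J(t)$, or $(\gamma,l)\in Z$ and $t\in X^\gamma_l\setminus E$. So $t'=t[l]$ works.
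\end{proof}

Let $c$ be the canonical extension of $d$ along $\lhd$, so that $c$ obeys $p$. It is $\prec$-monotone and agrees with $c_q$ on $T\cap M$, which includes $E_q$. By (M1), each promised edge of $q$ either belongs to $\prec$ or has both ends in $M$. So $c$ also obeys $q$.

By Lemma \ref{amalgam}, $p$ and $q$ are compatible. Hence so are the distinct members $p_0$ and $p_1$ of $W$. This contradiction completes the proof of Lemma \ref{Scc}.
\end{proof}

Let $G$ be $\mathbb S$-generic. Then $V[G]$ has the same cofinalities as $V$, it satisfies $\nu^{<\nu}=\nu$ and $2^\kappa=\kappa^+$, and it has the same values of $\mu^\kappa$ for $\mu\ge\kappa$.

\section{Name analysis}\label{analysis}

Charts are always taken from $V$. A {\em code} is a triple $a=(u,\beta,r)$, where $(u,\beta)$ is a chart and $r$ is a small partial function from $u$ to $2$. For a total colouring $c$, define a partial function from $u$ to $2$ by
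\[
f^c_a(b)=\begin{cases}r(b)&\text{if }b\in\dom(r),\\ c(b\res\beta)&\text{if }b\in u\setminus\dom(r)\text{ and }c(b\res\beta)\ne*.\end{cases}
\]
We omit $r$ from the notation when it is empty, and $c$ when it is $c_G$. If $c$ is $\prec$-monotone, then $f^c_{u,\beta}\subseteq f^c_{u,\beta+1}$.

\begin{definition}
In $V[G]$, let $\mathbb P$ be the set of partial functions $g$ from $\Lambda$ to $2$ such that $g\subseteq_\nu f_{u,\beta}$ for some chart $(u,\beta)$. It is ordered by reverse inclusion.
\end{definition}

\begin{lemma}\label{Pbasic}
In $V[G]$:
\begin{enumerate}
\item If $(u,\beta)$ and $(u',\beta')$ are charts with $u\subseteq u'$ and $\beta\le\beta'$, then $f_{u,\beta}\subseteq_\nu f_{u',\beta'}$.
\item For any $\kappa$ conditions there is a chart $(u,\beta)$ such that each of them, $g$ say, has $\dom(g)\subseteq u$ and $g\subseteq_\nu f_{u,\beta}$.
\item The conditions $f_a$ are dense. The union of a small set of conditions is a condition provided that it is a function. In particular $\mathbb P$ is $\nu$-closed.
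\item For $g\in\mathbb P$ and $\xi<\lambda$, there are unboundedly many $n<\nu$ with $b_{\xi,n}\notin\dom(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clause (1) follows from \eqref{coherence} for the promise $(u\res\beta',\beta)$, and is trivial if $\beta=\beta'$.

For (2), choose a witnessing chart for each condition. The branches in these charts and in the domains of the conditions form a set of size at most $\kappa$. By Lemma \ref{Scc} this set is contained in some $u\in V$ of size $\kappa$. Take $\beta$ large enough and apply (1).

Clause (3) follows from (2). Indeed $g\subseteq f_{u,\beta,r}$, where the small function $r=g\setminus f_{u,\beta}$ belongs to $V$, and a union of fewer than $\nu$ small sets is small.

For (4), it suffices to show that for all $\beta$ and $\xi$ there are unboundedly many $n$ with $c_G(b_{\xi,n}\res\beta)=*$. Given $p\in\mathbb S$, every large enough $n<\nu$ lies outside $E_p\res0$. For such $n$, the canonical extension of $\sigma_p$ gives $b_{\xi,n}\res\beta$ the colour $*$. By Lemma \ref{amalgam} some extension of $p$ does the same.
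\end{proof}

The next lemma lets us establish statements about $\mathbb P$ by exhibiting a single colouring, which need not be generic.

\begin{lemma}\label{transfer}
Let $a=(u,\beta,r)$ and $a'=(u',\beta',r')$ be codes. Let $c$ be a total colouring, in $V$ or in an $\mathbb S$-generic extension, which obeys $p$ and $p'$.
\begin{enumerate}
\item If $f^c_a\cup f^c_{a'}$ is a function, then some $q\le p,p'$ forces that $f_a$ and $f_{a'}$ are compatible.
\item If $u\subseteq u'$, $\beta\le\beta'$ and $f^c_a\subseteq f^c_{a'}$, then some $q\le p,p'$ forces that $f_a\subseteq f_{a'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\beta\le\beta'$. Put $v=u\cap u'$. By Lemma \ref{amalgam}, choose $q\le p,p'$ with $\sigma_q\subseteq c$ such that $b\res\beta'\in E_q$ for all $b\in\dom(r)\cup\dom(r')$. If $\beta<\beta'$, require also that $(v\res\beta',\beta)\in\Phi_q$.

Let $c'$ be any colouring which obeys $q$, and let $b\in v$. If $b\res\beta'\in E_q$, then $b\res\beta\in E_q$ as well. In this case $f^{c'}_a$ and $f^{c'}_{a'}$ behave at $b$ exactly as $f^c_a$ and $f^c_{a'}$ do. Otherwise $b\notin\dom(r)\cup\dom(r')$ and $c'(b\res\beta)\sqsubseteq c'(b\res\beta')$. In this case, if $f^{c'}_a(b)$ is defined then $f^{c'}_{a'}(b)$ is defined and equal to it. Both conclusions follow.
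\end{proof}

\begin{lemma}\label{Pcc}
$\mathbb P$ is $\kappa^+$-cc in $V[G]$.
\end{lemma}

\begin{proof}
Work in $V$, and suppose that $p$ forces $\langle\dot g_\alpha:\alpha<\kappa^+\rangle$ to be an antichain. Choose $p_\alpha\le p$ and codes $a_\alpha=(u_\alpha,\beta_\alpha,r_\alpha)$ such that $p_\alpha$ forces $\dot g_\alpha\subseteq f_{a_\alpha}$.

Let $Y_\alpha$ consist of $E_{p_\alpha}$ and the ends of those promised edges of $p_\alpha$ which do not belong to $\prec$. By Lemma \ref{rank}(4), $|Y_\alpha|\le\nu$. Thinning out, we may assume that a single $\xi<\kappa$ bounds the ranks of the nodes in all the sets $Y_\alpha$. Let $S_\alpha$ be the closure under $\prec$-predecessors of
\[
Y_\alpha\cup\{t\in T_{\beta_\alpha}:\varrho(t)\le\xi\}.
\]
Then $|S_\alpha|\le\nu$, and all its nodes have rank at most $\xi$.

Let $d_\alpha$ be the restriction to $S_\alpha$ of a colouring which obeys $p_\alpha$. Every total $\prec$-monotone extension of $d_\alpha$ obeys $p_\alpha$. Let $c_\alpha$ be the canonical extension of $d_\alpha$ along $\prec$. It gives the colour $*$ to all nodes of rank above $\xi$, so $f^{c_\alpha}_{a_\alpha}$ has size at most $\nu$.

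Since $\kappa^\nu=\kappa$, the $\Delta$-system lemma gives $\alpha\ne\alpha'$ such that both $d_\alpha\cup d_{\alpha'}$ and $f^{c_\alpha}_{a_\alpha}\cup f^{c_{\alpha'}}_{a_{\alpha'}}$ are functions. The colouring $d_\alpha\cup d_{\alpha'}$ is $\prec$-monotone, because both domains are closed under predecessors. Its canonical extension $c$ along $\prec$ obeys $p_\alpha$ and $p_{\alpha'}$.

On level $\beta_\alpha$ the colourings $c$ and $c_\alpha$ agree: nodes of rank at most $\xi$ are in $S_\alpha$, and the others receive $*$. The same holds for $\alpha'$. So $f^c_{a_\alpha}\cup f^c_{a_{\alpha'}}$ is a function. By Lemma \ref{transfer}(1), some extension of $p$ forces $\dot g_\alpha$ and $\dot g_{\alpha'}$ to be compatible, a contradiction.
\end{proof}

\begin{lemma}\label{Ppreserve}
$\mathbb P$ preserves cofinalities over $V[G]$.
\end{lemma}

\begin{proof}
By $\nu$-closure and Lemma \ref{Pcc}, it remains to show that every $\dot h:\nu\to\kappa$ is forced to be bounded. Let $g\in\mathbb P$, and for $n<\nu$ let $\mathcal A_n$ be a maximal antichain deciding $\dot h(n)$. These antichains have size at most $\kappa$. By Lemma \ref{Pbasic} there is $g^*\supseteq g$ such that $g'\subseteq_\nu g^*$ for all $g'\in\bigcup_n\mathcal A_n$.

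As $g'$ ranges over the members of $\mathcal A_n$ compatible with $g^*$, the small functions $g'\setminus g^*$ are pairwise incompatible. Since $\nu^{<\nu}=\nu$, there are at most $\nu$ of them. So $g^*$ forces a bound on $\dot h$.
\end{proof}

Let $H$ be $\mathbb P$-generic over $V[G]$. We now come to the property for which the forcing was designed.

\begin{lemma}\label{density}
Every function from $\kappa$ to the ordinals in $V[G][H]$ has a restriction of size $\kappa$ which lies in $V[G]$.
\end{lemma}

\begin{proof}
Work in $V[G]$. Let $g\in\mathbb P$ and let $\dot h$ name such a function. We will extend $g$ to decide $\dot h(\alpha)$ for unboundedly many $\alpha$.

For each $\alpha<\kappa$, choose at most $\kappa$ codes $a$ such that the conditions $f_a$ form a maximal antichain deciding $\dot h(\alpha)$. Let $\mathcal C$ be the set of all resulting pairs $(\alpha,a)$. By Lemma \ref{Scc}, there is a set $N\in V$ of at most $\kappa$ triples $(w,\alpha,a)$, where $w\in\mathbb S$, $\alpha<\kappa$ and $a$ is a code, such that
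\[
\mathcal C=\{(\alpha,a):(w,\alpha,a)\in N\text{ for some }w\in G\}.
\]
We regard $N$ as a name for $\mathcal C$. Choose a chart $(u,\beta)$ such that:
\begin{itemize}
\item $\dom(g)\subseteq u$ and $g\subseteq_\nu f_{u,\beta}$.
\item Every code $(u',\beta',r')$ occurring in $N$ has $u'\subseteq u$ and $\beta'\le\beta$.
\item No condition $w$ occurring in $N$ mentions a level above $\beta$.
\end{itemize}

\begin{claim}\label{root}
There is a small partial function $r$ from $u$ to $2$ such that $g\subseteq f_{u,\beta,r}$ and the following holds:
\begin{itemize}
\item[$(\dagger)$] For every small $Y\subseteq u$ and every $\alpha_0<\kappa$, there is $(\alpha,a)\in\mathcal C$ with $\alpha>\alpha_0$ such that $f_a$ is compatible with $f_{u,\beta,r}$ and $\dom(f_a\setminus f_{u,\beta,r})\cap Y=\emptyset$.
\end{itemize}
\end{claim}

\begin{proof}
Let $r_0=g\setminus f_{u,\beta}$ and $g^*=f_{u,\beta,r_0}$. For each $\alpha$, choose $(\alpha,a_\alpha)\in\mathcal C$ with $f_{a_\alpha}$ compatible with $g^*$. The functions $s_\alpha=f_{a_\alpha}\setminus g^*$ are small, and their domains lie in $u\setminus\dom(g^*)$. Since $\nu^{<\nu}=\nu$, there are a function $s$ and $\kappa$ many $\alpha$ such that $s\subseteq s_\alpha$ and the functions $s_\alpha\setminus s$ have pairwise disjoint domains. Put $r=r_0\cup s$.
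\end{proof}

The objects $N$, $u$, $\beta$ and $r$ all belong to $V$. Fix $p\in G$ which forces $(\dagger)$. Since $f_{u,\beta+1,r}\supseteq f_{u,\beta,r}\supseteq g$, the next claim shows that $f_{u,\beta+1,r}$ is the desired extension of $g$.

\begin{claim}
The condition $p$ forces that for unboundedly many $\alpha$ there is $(\alpha,a)\in\mathcal C$ with $f_a\subseteq f_{u,\beta+1,r}$.
\end{claim}

\begin{proof}
Let $p'\le p$ and $\alpha_0<\kappa$. The set
\[
Y=\{b\in u:b\res\beta\le_Tt\text{ for some }t\in E_{p'}\}
\]
is small, because $b\mapsto b\res\beta$ is injective on $u$.

Let $G'$ be generic over $V$ with $p'\in G'$, and put $c=c_{G'}$. Applying $(\dagger)$ in $V[G']$, we find $(w,\alpha,a)\in N$ with $w\in G'$ and $\alpha>\alpha_0$ such that the domain of
\[
s=f^c_a\setminus f^c_{u,\beta,r}
\]
is a subset of $u$ disjoint from both $Y$ and $\dom(f^c_{u,\beta,r})$. In particular $c(b\res\beta)=*$ for all $b\in\dom(s)$.

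Define a colouring $d$ as follows. It agrees with $c$ on $E_{p'}$ and on all levels up to and including $\beta$. For $b\in\dom(s)$, it gives the node $b\res(\beta+1)$ the colour $s(b)$. These last nodes are distinct, and by the choice of $Y$ none of them is $\le_T$-below a member of $E_{p'}$. By Lemma \ref{forest}(1), all their $\lhd_{p'}$-predecessors have colour $*$. Since $c$ obeys $p'$, it follows that $d$ is $\lhd_{p'}$-monotone.

Let $c'$ be the canonical extension of $d$ along $\lhd_{p'}$. It obeys $p'$. It also obeys $w$, because it is $\prec$-monotone and agrees with $c$ on every level mentioned by $w$. Moreover $f^{c'}_{u,\beta+1}\supseteq f^c_{u,\beta}\cup s$, and hence
\[
f^{c'}_a=f^c_a\subseteq f^c_{u,\beta,r}\cup s\subseteq f^{c'}_{u,\beta+1,r}.
\]
By Lemma \ref{transfer}(2), some $q\le p',w$ in $\mathbb S$ forces $f_a\subseteq f_{u,\beta+1,r}$. As $q\le w$, it also forces $(\alpha,a)\in\mathcal C$. The claim follows by density.
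\end{proof}

This completes the proof of Lemma \ref{density}.
\end{proof}

The union of $H$ is a total function $x:\Lambda\to2$. For $\xi<\lambda$ and $n<\nu$, let $x_\xi(n)=x(b_{\xi,n})$. The last lemma of this section adapts the usual proof that Silver forcing adds a splitting real.

\begin{lemma}\label{splitting}
In $V[G][H]$ we have $\mathfrak r(\nu)\ge\lambda$.
\end{lemma}

\begin{proof}
Work in $V[G]$. Fix a function $\varepsilon:{}^{<\nu}2\to2$ whose value changes whenever a single entry of its argument is changed. For example, choose representatives modulo finite difference among the sequences of each length, and count the differences from the representative modulo $2$.

Let $\theta<\lambda$, and let $\dot R_\zeta$ for $\zeta<\theta$ name unbounded subsets of $\nu$. For all $\zeta$ and $n<\nu$, fix a maximal antichain $\mathcal A_{\zeta,n}$ deciding the least element of $\dot R_\zeta$ above $n$. The domains of all these conditions contain at most $\theta\cdot\kappa<\lambda$ branches. Choose $\xi$ so that they contain none of the branches $b_{\xi,n}$.

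Let $g\in\mathbb P$, $\zeta<\theta$, $n_0<\nu$ and $i<2$. By Lemma \ref{Pbasic}(4), choose $n>n_0$ with $b_{\xi,n}\notin\dom(g)$. Choose $g'\in\mathcal A_{\zeta,n}$ compatible with $g$, and say that $g'$ forces $m\in\dot R_\zeta$, where $m>n$. The condition $g\cup g'$ is still undefined at $b_{\xi,n}$. So by adding a small function to it we can decide $x_\xi\res m$ in such a way that $\varepsilon(x_\xi\res m)=i$. Thus the set $\{m<\nu:\varepsilon(x_\xi\res m)=0\}$ is forced to split every $\dot R_\zeta$.
\end{proof}

\section{The main theorem}\label{mainsection}

\begin{theorem}\label{main}
Assume GCH. Let $\nu$ be an infinite regular cardinal, let $\kappa=\nu^+$, and let $\lambda$ be a cardinal with $\cf(\lambda)>\kappa$. Then there is a cofinality-preserving generic extension, with no new sequences of ordinals of length less than $\nu$, in which:
\begin{enumerate}
\item $2^\nu=2^\kappa=\lambda$.
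\item $D(\kappa)=\mathfrak r(\kappa)=\kappa^+$.
\item Every uniform ultrafilter on $\kappa$ has $\pi$-character $\kappa^+$ and character $\lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}
Force first as in Lemma \ref{scaffoldexists} to obtain $V$, then with $\mathbb S$, and then with $\mathbb P$. Each step preserves cofinalities and adds no small sequences of ordinals.

In $V[G]$ we have $\lambda^\kappa=\lambda$, and $\mathbb P$ is a $\kappa^+$-cc poset of size at most $\lambda$. So $2^\kappa\le\lambda$ in $V[G][H]$. Lemma \ref{splitting} gives $\lambda\le\mathfrak r(\nu)\le2^\nu$, which proves (1).

Apply Lemma \ref{density} to the increasing enumeration of an unbounded subset of $\kappa$. We see that $[\kappa]^\kappa\cap V[G]$ is a dense family in $V[G][H]$. It has size $\kappa^+$, which proves (2) and the assertion about $\pi$-characters. The assertion about characters follows from (1) and Lemmas \ref{character} and \ref{splitting}.
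\end{proof}

Taking $\nu=\omega$ and $\lambda=\aleph_3$ answers Kunen's question. Taking $\nu=\omega_1$ and $\lambda=\aleph_4$ gives a model of CH with $\mathfrak r(\omega_2)=D(\omega_2)=\aleph_3<2^{\aleph_2}=\aleph_4$.

\begin{theorem}\label{main2}
Under the hypotheses of Theorem \ref{main}, let $\theta$ be a cardinal with $\kappa<\theta\le\lambda$ and $\cf(\theta)\ne\kappa$. Then there is a cofinality-preserving generic extension in which $D(\kappa)=\mathfrak r(\kappa)=\theta$ and $2^\kappa=\lambda$. In particular, every uniform ultrafilter on $\kappa$ has $\pi$-character $\theta$.
\end{theorem}

\begin{proof}
Let $\mathbb C$ be the finite support forcing which adds $\theta$ Cohen reals, and let $C$ be generic for it over $V[G][H]$. Clearly $2^\kappa=\lambda$ in the extension. Any family of fewer than $\theta$ subsets of $\kappa$ depends on fewer than $\theta$ coordinates. A Cohen subset of $\kappa$ formed from $\kappa$ other coordinates splits all its unbounded members. So $\mathfrak r(\kappa)\ge\theta$.

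In $V[G]$, identify $\mathbb C\times\kappa$ with $\theta$. Let $\mathcal E$ be the set of functions in $V[G]$ from an unbounded subset of $\kappa$ into a bounded subset of $\theta$. There we have $\mu^\kappa\le\mu^+$ for all $\mu\ge\kappa$, so $|\mathcal E|\le\theta$. By Lemma \ref{density} and the fact that $\cf(\theta)\ne\kappa$, every function from $\kappa$ to $\theta$ in $V[G][H]$ has a restriction in $\mathcal E$. For $e\in\mathcal E$, put
\[
B_e=\{\xi:e(\alpha)=(p,\xi)\text{ for some }\alpha\in\dom(e)\text{ and }p\in C\}.
\]

Suppose that $p\in\mathbb C$ forces $\dot A$ to be unbounded in $\kappa$. In $V[G][H]$, choose for each $\alpha<\kappa$ a condition $p_\alpha\le p$ and an ordinal $\xi_\alpha\ge\alpha$ such that $p_\alpha$ forces $\xi_\alpha\in\dot A$. Let $e\in\mathcal E$ be a restriction of $\alpha\mapsto(p_\alpha,\xi_\alpha)$. Then $B_e$ is forced to be a subset of $\dot A$. Among the conditions $p_\alpha$ for $\alpha\in\dom(e)$ there is a $\Delta$-system indexed by $\kappa$ many $\alpha$. Its root extends $p$ and forces $B_e$ to be unbounded. So the unbounded sets $B_e$ form a dense family, and $D(\kappa)\le\theta$.
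\end{proof}

\begin{remark}
In the model of Theorem \ref{main}, the Boolean algebra $\mathcal P(\kappa)/[\kappa]^{<\kappa}$ has a dense subset of size $\kappa^+$. Also, if $\cf(\mu)>\kappa^+$, then every function from $\mu\times\kappa$ to $\nu$ is constant on a product of a set of size $\mu$ with a set of size $\kappa$. Indeed each section is constant on a member of the dense family, and $\mu$ many sections share the same member and value. With $\lambda=\kappa^{++}$ this gives the strong polarised partition relation for the pair $(2^\kappa,\kappa)$ together with $2^\kappa=\kappa^{++}$.
\end{remark}

\begin{remark}
The construction uses the regularity of $\nu$ throughout. We do not know whether $D(\kappa)=\kappa^+<2^\kappa$ is possible when $\kappa$ is weakly inaccessible or the successor of a singular cardinal. Nor do we know whether it can hold at two consecutive cardinals.
\end{remark}

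\begin{thebibliography}{99}

\bibitem{Baumgartner} J.~E. Baumgartner, \emph{Almost-disjoint sets, the dense set problem and the partition calculus}, Ann. Math. Logic \textbf{9} (1976), 401--439.

\bibitem{BG} O.~Ben-Neria and S.~Garti, \emph{On configurations concerning cardinal characteristics at regular cardinals}, arXiv:1905.06067.

\bibitem{BFFM} A.~D. Brooke-Taylor, V.~Fischer, S.-D. Friedman and D.~C. Montoya, \emph{Cardinal characteristics at $\kappa$ in a small $\mathfrak u(\kappa)$ model}, Ann. Pure Appl. Logic \textbf{168} (2017), 37--49.

\bibitem{CM} J.~Cummings and C.~Morgan, \emph{Ultrafilters on singular cardinals of uncountable cofinality}, arXiv preprint, 2019.

\bibitem{DS} M.~D\v zamonja and S.~Shelah, \emph{Universal graphs at the successor of a singular cardinal}, J. Symbolic Logic \textbf{68} (2003), 366--388.

\bibitem{FS} V.~Fischer and D.~T. Soukup, \emph{More ZFC inequalities between cardinal invariants}, arXiv:1802.02791.

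\bibitem{GGS} S.~Garti, M.~Gitik and S.~Shelah, \emph{Cardinal characteristics at $\aleph_\omega$}, Acta Math. Hungar. \textbf{160} (2020), 320--336.

\bibitem{GMS} S.~Garti, M.~Magidor and S.~Shelah, \emph{On the spectrum of characters of ultrafilters}, Notre Dame J. Form. Log. \textbf{59} (2018), 371--379.

\bibitem{GS} S.~Garti and S.~Shelah, \emph{The ultrafilter number for singular cardinals}, Acta Math. Hungar. \textbf{137} (2012), 296--301.

\bibitem{Grigorieff} S.~Grigorieff, \emph{Combinatorics on ideals and forcing}, Ann. Math. Logic \textbf{3} (1971), 363--394.

\bibitem{Kojman} M.~Kojman, \emph{Splitting families of sets in ZFC}, arXiv:1209.1307.

\bibitem{KoszmiderSemi} P.~Koszmider, \emph{Semimorasses and nonreflection at singular cardinals}, Ann. Pure Appl. Logic \textbf{72} (1995), 1--23.

\bibitem{KoszmiderChain} P.~Koszmider, \emph{On the existence of strong chains in $\wp(\omega_1)/\mathrm{Fin}$}, J. Symbolic Logic \textbf{63} (1998), 1055--1062.

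\bibitem{KP} K.~Kunen and K.~Prikry, \emph{On descendingly incomplete ultrafilters}, J. Symbolic Logic \textbf{36} (1971), 650--652.

\bibitem{Miller} A.~W. Miller, \emph{Some interesting problems}, arXiv:math/9604209.

\bibitem{RS} D.~Raghavan and S.~Shelah, \emph{A small ultrafilter number at smaller cardinals}, arXiv:1904.02379.

\bibitem{Todorcevic} S.~Todorcevic, \emph{Walks on ordinals and their characteristics}, Progress in Mathematics, vol.~263, Birkh\"auser, 2007.

\bibitem{Velleman} D.~Velleman, \emph{Simplified morasses with linear limits}, J. Symbolic Logic \textbf{49} (1984), 1001--1021.

\end{thebibliography}

\end{document}
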